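\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[british]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title[A diagonal mean value estimate via Schatten norms]{A diagonal mean value estimate for Weyl sums via Schatten norms and its applications}
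\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove square-root cancellation, up to a power of the logarithm, in every moment below $k+1$ of a suitable smooth Weyl sum of degree $k$. This determines the exponent of growth of the set of sums of $s$ positive $k$-th powers whenever $2s\leq k+1$. We give further applications to sums of unlike powers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Diagonal Behaviour For Weyl Sums}
Mean values of Weyl sums underlie most of what is known about sums of powers, from Waring's problem \cite{BW,CD,Vaughan,WLarge} to the density of sums of three cubes \cite{WCubes}. Let $N_{k,s}(X)$ count the integers up to $X$ which are sums of $s$ positive $k$-th powers. Trivially $N_{k,s}(X)\leq X^{s/k}$, and it is an old conjecture that this is the true order of magnitude for $s<k$. Even the weaker assertion
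\begin{equation}\label{conjecture}
N_{k,s}(X)\gg_{\epsilon} X^{s/k-\epsilon}
\end{equation}
is open in general; see \cite{EG} and \cite[Problems 323 and 325]{Bloom}. For a set of integers $\cA\subseteq[1,P]$, write
\[
F_{\cA}(\alpha)=\sum_{y\in\cA}e(\alpha y^k),\qquad e(z)=e^{2\pi iz}.
\]
By the Cauchy--Schwarz inequality, \eqref{conjecture} follows if some set with $\#\cA\gg P^{1-\epsilon}$ satisfies the diagonal bound
\begin{equation}\label{diagonal}
\int_0^1|F_{\cA}(\alpha)|^{2s}\dd\alpha\ll_\epsilon P^{s+\epsilon}.
\end{equation}
This is classical for $s\leq 2$. For $s\geq3$ the main results are as follows.
\begin{itemize}
\item Browning--Heath-Brown \cite{BHB}: \eqref{diagonal} holds for $s=3$ and $k\geq 33$. Salberger \cite{Salberger} extended this to $k>25$.
\item Salberger--Wooley \cite{SW}: \eqref{diagonal} holds whenever
\begin{equation}\label{SWrange}
k\geq(2s-1)^{4s}.
\end{equation}
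\item Vaughan \cite{Vaughan} and Wooley \cite{WLarge,WQuasi,WBreaking}: when $\cA$ is a set of smooth numbers,
\begin{equation}\label{quasi}
\int_0^1|F_{\cA}(\alpha)|^{2s}\dd\alpha\ll_\epsilon P^{s+\delta_{k,s}+\epsilon}
\end{equation}
for certain explicit $\delta_{k,s}>0$, which tend to $0$ as $k\to\infty$ provided that $s=o(\sqrt{k})$.
\end{itemize}
The first two items come from the determinant method. They give asymptotic formulae, but require $k$ to be very large in terms of $s$. The third applies for all $k$ and $s$, but always loses a power of $P$. The recent work of Chow and Dietmann \cite{CD} and of Davidson \cite{Davidson} concerns the opposite end of the problem, where the moment is so large that the major arcs dominate. Our main result gives diagonal behaviour in a range which is linear in $k$, and loses only a power of the logarithm.

\begin{theorem}\label{main}
Let $k\geq4$ be an integer and let $t$ be a real number with $0<2t<k+1$. There is a constant $C=C(k,t)$ such that, for every sufficiently large $P$, some set of integers $\cA\subseteq[1,P]$ satisfies
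\[
\#\cA\geq\frac{P}{(\log P)^{C}}\qquad\text{and}\qquad\int_0^1|F_{\cA}(\alpha)|^{2t}\dd\alpha\leq P^{t}(\log P)^{C}.
\]
\end{theorem}

The theorem is proved in \S\ref{mainsection}. Since it allows real moments, it may be applied to several degrees at once. Given $\mathbf{k}=(k_1,\ldots,k_s)$, let $N_{\mathbf{k}}(X)$ count the integers up to $X$ of the form $y_1^{k_1}+\cdots+y_s^{k_s}$ with positive integers $y_i$.

\begin{corollary}\label{unlike}
Let $k_1,\ldots,k_s\geq2$ be integers and put $\gamma=\sum_i1/k_i$. If
\begin{equation}\label{unlikecondition}
\sum_{i=1}^s\frac{1}{k_i+1}<\frac12,
\end{equation}
then $N_{\mathbf{k}}(X)\gg X^{\gamma}(\log X)^{-C}$ for large $X$ and some $C=C(\mathbf{k})$. If the two sides of \eqref{unlikecondition} are equal, then $N_{\mathbf{k}}(X)\gg X^{\gamma-\epsilon}$ for every $\epsilon>0$. The implied constants depend only on $\mathbf{k}$ and $\epsilon$.
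\end{corollary}

Taking all the exponents equal gives the following.

\begin{corollary}\label{like}
The conjecture \eqref{conjecture} holds whenever $k\geq 2s-1$. When $k\geq2s$ we have
\[
\frac{X^{s/k}}{(\log X)^{C}}\ll_k N_{k,s}(X)\leq X^{s/k}
\]
for large $X$ and some $C=C(k)$.
\end{corollary}

The range $k\geq2s-1$ should be compared with \eqref{SWrange}. For sums of three $k$-th powers, it leaves \eqref{conjecture} open only for $k=3$ and $k=4$. For $k=2s$ large, the exponents in \eqref{quasi} give roughly $N_{k,s}(X)\gg X^{0.4328}$, whereas Corollary \ref{like} gives the correct exponent $1/2$. Note also that \eqref{unlikecondition} permits $\gamma>1/2$, so the sets in Corollary \ref{unlike} can be denser than the squares.

We now describe the proof. As in Vaughan's iterative method \cite{Vaughan} and Wooley's efficient differencing \cite{WLarge}, we force most of the variables to be divisible by a prime $p$, which imposes a congruence modulo $p^k$ on the others. Like Chow and Dietmann \cite{CD}, we use integers having one prime factor in each of several prescribed ranges. The new step is to record these congruences in the rows and columns of a matrix, and to bound a Schatten norm of that matrix instead of the original sum. Each new congruence is assigned to the shorter side. The matrix then stays roughly square while becoming sparser, and eventually the trivial bound for it is essentially sharp. Singular values and traces of matrices of exponentials also appear, in a different way, in the large value estimates of Guth and Maynard \cite{GM}.

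Two further devices are needed. Allowing rational variables lets us merge the matrices belonging to different primes $p$, and this is why the range is $k+1$ rather than $k$. An interpolation argument gives a saving in the terms which carry no congruence. This saving allows the primes to grow during the iteration, so that the final loss is only logarithmic.

\subsection{Sums of a square and higher powers}
Our second application concerns the integers
\begin{equation}\label{squareplus}
x^2+y_1^{k_1}+\cdots+y_s^{k_s}.
\end{equation}
If $\sum_i1/k_i<1/2$, then only $O(X^{1-c})$ of these lie below $X$, for some $c>0$. The critical case $\sum_i1/k_i=1/2$ has been studied by means of the Erd\H{o}s--Hooley $\Delta$-function, beginning with Hooley \cite{Hooley} and continuing with Tenenbaum \cite{Tenenbaum}, Robert \cite{Robert}, Koukoulopoulos and Tao \cite{KT}, and de la Bret\`eche and Tenenbaum \cite{BT}. For certain tuples $\mathbf{k}$, such as $(4,4)$ and $(3,6)$, this approach gives lower bounds of the shape $X/(\log\log X)^{C}$. These are stronger than what we prove below. However, the approach requires a diagonal bound for the higher powers, and that was available only in special cases. For a square and three sixth powers we are not aware of even the bound $X^{1-\epsilon}$ in the literature. Theorem \ref{main} removes the restriction on the exponents.

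\begin{corollary}\label{square}
Let $k_1,\ldots,k_s\geq2$ be integers with $\sum_i1/k_i\geq1/2$. There is a constant $C=C(\mathbf{k})$ such that, for large $X$, at least $X(\log X)^{-C}$ integers up to $X$ are of the form \eqref{squareplus}.
\end{corollary}

We do not remove the logarithms in Corollaries \ref{like} and \ref{square}. The set $\cA$ constructed below has density zero, so our argument does not give the exact order of magnitude in either problem.

In \S\ref{technical} we record a divisor sum estimate and use it to treat the degrees $2$ and $3$. The corollaries are deduced in \S\ref{applications}.

\section{Schatten Norms and Weyl Sums}\label{mainsection}

This section contains the proof of Theorem \ref{main}. By H\"older's inequality we may assume that $2\leq t<(k+1)/2$. We fix
\begin{equation}\label{parameters}
\theta=\frac1{t-1},\qquad \nu=\min\left\{\frac1t,\ \frac{k+1}{4t}-\frac12\right\},\qquad\eta=\frac{\nu}{28k},
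\end{equation}
so that $0<\theta\leq1$ and $0<\nu\leq1/2$. Throughout the section, implied constants depend only on $k$ and $t$.

\subsection{A matrix inequality}
For a rectangular complex matrix $X$, put $|X|=(X^*X)^{1/2}$ and $\|X\|_{S_q}=(\tr|X|^q)^{1/q}$. We interpret $\|X\|_{S_\infty}$ as the operator norm. Let $\Av$ denote the average of a periodic function on $\R$ over a period. For a periodic matrix-valued function $X$, set
\[
\|X\|_q=\left(\Av\tr|X|^q\right)^{1/q},
\]
with the usual convention for $q=\infty$. For $1\leq q\leq\infty$ these norms satisfy the triangle inequality and H\"older's inequality. They are unchanged by transposition, by multiplication by unitary matrices, and by dilation of the variable. We also use the standard fact that the spaces $S_q$ form a complex interpolation scale, as do the spaces $L^q([0,1];S_q)$. Thus the three lines theorem and the Riesz--Thorin theorem hold for them. See \cite[Chapter 2]{Simon} and \cite[\S2]{PX}.

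\begin{lemma}\label{threelines}
Let $X$ and $Y$ be continuous matrix-valued functions of the same size, with a common period. Then
\[
\|XY^*\|_t\leq\|X\|_{2t}^{1-\theta}\left(\Av\tr\left(X^*X|Y|^{2t-2}\right)\right)^{\theta/2}.
\]
\end{lemma}

\begin{proof}
First fix the value of the variable. The matrices $XY^*$ and $X|Y|$ have the same non-zero singular values, since each gives $XY^*YX^*$ when multiplied on the right by its adjoint. For $\delta>0$, consider the entire function
\[
z\longmapsto X(|Y|+\delta)^{(t-1)z},
\]
which is bounded on the strip $0\leq\Re z\leq1$. On the line $\Re z=0$ its $S_{2t}$-norm is $\|X\|_{S_{2t}}$. On the line $\Re z=1$ its $S_2$-norm is $\|X(|Y|+\delta)^{t-1}\|_{S_2}$. We have
\begin{equation}\label{exponents}
\frac1t=\frac{1-\theta}{2t}+\frac{\theta}{2}.
\end{equation}
Applying the three lines theorem at $z=\theta$ and letting $\delta\to0$, we find that
\[
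\|XY^*\|_{S_t}\leq\|X\|_{S_{2t}}^{1-\theta}\,\big\|X|Y|^{t-1}\big\|_{S_2}^{\theta}.
\]
Now average over the variable, using H\"older's inequality with the exponents in \eqref{exponents}.
\end{proof}

\subsection{The set of variables}
Let $n$ be a sufficiently large integer. Let $a_1$ be the least integer with
\[
2^{a_1}\geq\max\left\{n^{8/\nu},\ (2k)^{2+\log n/\log(1+\eta)}\right\},
\]
and define $a_{j+1}=\lceil(1+\eta)a_j\rceil$ and $R_j=2^{a_j}$. Since $n$ is large we have $\eta a_1\geq1$, and so
\begin{equation}\label{growth}
(1+\eta)a_j\leq a_{j+1}\leq(1+2\eta)a_j\leq2a_j.
\end{equation}
Let $J\geq1$ be the largest integer for which $a_2+\cdots+a_J+2a_{J+1}\leq n$. Then $(1+\eta)^J\leq n$, and therefore
\begin{equation}\label{sizes}
J\ll\log n,\qquad \max\left\{n^{8/\nu},\,2^{J+1},\,3k^J\right\}\leq R_1\leq n^{O(1)}.
\end{equation}

Write $\cP_i$ for the set of primes in $(2^i,2^{i+1}]$. For $1\leq j\leq J+1$ and $m\in\Z$, let $\cA_j(m)$ be the set of all products $p_j\cdots p_{J+1}$ with $p_l\in\cP_{i_l}$, where the indices are subject to
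\begin{equation}\label{pattern}
a_l\leq i_l<a_{l+1}\ \ (j\leq l\leq J),\qquad a_{J+1}\leq i_{J+1}\leq5a_{J+1},\qquad i_j+\cdots+i_{J+1}=m.
\end{equation}
For $j\leq J$ there is a disjoint decomposition
\begin{equation}\label{peel}
\cA_j(m)=\bigsqcup_{a_j\leq i<a_{j+1}}\ \bigsqcup_{p\in\cP_i}p\,\cA_{j+1}(m-i).
\end{equation}
The set in Theorem \ref{main} will be $\cA_1(n)$.

\begin{lemma}\label{density}
We have $\cA_1(n)\subseteq[1,2^nR_1]$ and $\#\cA_1(n)\geq2^nn^{-O(1)}$.
\end{lemma}

\begin{proof}
Every element is at most $2^{n+J+1}$, so the first claim follows from \eqref{sizes}. For the second, choose $i_l\in[a_l,a_{l+1})$ arbitrarily for $l\leq J$, and put $i_{J+1}=n-i_1-\cdots-i_J$. The definition of $J$ gives $i_{J+1}\geq a_{J+1}$, and the maximality of $J$ gives
\[
i_{J+1}\leq n-a_1-\cdots-a_J<a_{J+1}+2a_{J+2}\leq5a_{J+1}.
\]
Thus \eqref{pattern} holds. By Chebyshev's estimates, $\#\cP_i\geq c2^i/i$ for an absolute constant $c>0$. By \eqref{growth}, the sum of $1/i$ over $[a_l,a_{l+1})$ is at least $\eta/2$. Hence
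\[
\#\cA_1(n)\geq2^n\,\frac{c}{n}\left(\frac{c\eta}{2}\right)^{J},
\]
and it remains to recall that $J\ll\log n$.
\end{proof}

\subsection{Matrix-valued Weyl sums}
Let $1\leq j\leq J+1$. Consider a triple $(m,I,I')$ in which $m\leq n$ is an integer, and $I,I'$ are disjoint sets of integers in $[a_1,a_j)$ with $\#I+\#I'\leq j-1$. Put
\begin{equation}\label{potential}
u=\sum_{i\in I}i,\qquad v=\sum_{i\in I'}i,\qquad\rho=m-\frac{k-3}{2}(u+v),\qquad\phi=\rho+\frac{k+1}{2t}(u+v).
\end{equation}
We call the triple a \emph{configuration of level $j$} if
\begin{equation}\label{admissible}
|u-v|\leq a_j\qquad\text{and}\qquad\rho\geq0.
\end{equation}
Since $k\geq4$, the second condition implies that $u+v\leq2n$.

Let $\cQ_i=\{p'/p:p,p'\in\cP_i,\ p\neq p'\}$. To a configuration we attach the product set
\[
\cX=\cA_j(m)\prod_{i\in I\cup I'}\cQ_i,
\]
which consists of positive rational numbers. Let $\cD=\prod_{i\in I}\cP_i$ and $\cD'=\prod_{i\in I'}\cP_i$, where an empty product of sets is $\{1\}$. In lowest terms, each $x\in\cX$ has the form $y/(dd')$ with $d\in\cD$ and $d'\in\cD'$, and $y$ has at most $J+1$ prime factors. By \eqref{sizes},
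\begin{equation}\label{heights}
y\leq2^{m+u+v}R_j,\qquad 2^u\leq d\leq2^uR_j,\qquad2^v\leq d'\leq2^vR_j.
\end{equation}
As $d$ and $d'$ are coprime, there is a unique partial fraction decomposition
\begin{equation}\label{partialfractions}
x^k\equiv r(x)+c(x)\pmod1,
\end{equation}
in which $r(x),c(x)\in\Q/\Z$ have exact denominators $d^k$ and $d'^k$ respectively.

The \emph{matrix of the configuration} has its rows indexed by the elements of $\Q/\Z$ whose exact denominator is $d^k$ for some $d\in\cD$. Its columns are indexed in the same way using $\cD'$. It is defined by
\[
A(\alpha)=\sum_{x\in\cX}e(\alpha x^k)E_{r(x),c(x)},
\]
where $E_{r,c}$ has a single non-zero entry, equal to $1$, in position $(r,c)$. The frequencies are rational, so $A$ is periodic. Exchanging $I$ and $I'$ transposes $A$ and leaves $\rho$ and $\phi$ unchanged. When $I=I'=\emptyset$, the matrix is $1\times1$ and is an ordinary Weyl sum.

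\begin{lemma}\label{counting}
Consider a configuration of level $j$ and write $R=R_j$. Its matrix $A$ has at most $2^{(k+1)(u+v)/2}R^{2k}$ rows, and each fibre of the maps $r$ and $c$ on $\cX$ has at most $2^{\rho}R^{2k}$ elements. Consequently,
\begin{equation}\label{trivial}
\|A\|_{2t}^2\leq2^{\phi+\rho}R^{5k}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{heights} there are at most $(2^uR)^{k+1}$ rows, and \eqref{admissible} gives $2^u\leq2^{(u+v)/2}R^{1/2}$. This proves the first claim, since $3(k+1)/2\leq2k$.

For the second claim we use an elementary fact. Given $b$ and $q$, at most $1+2YZ/q$ pairs of coprime positive integers $y\leq Y$, $z\leq Z$ satisfy $y\equiv bz\pmod q$. To see this, order the points $(y,z)$ by slope. The determinant of two consecutive points is a non-zero multiple of $q$, so together with the origin they span a triangle of area at least $q/2$. These triangles have disjoint interiors and lie in a rectangle of area $YZ$.

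Now the value of $r(x)$, for $x=y/(dd')$, determines $d$ and the class of $(y/d')^k$ modulo $d^k$. The unit group modulo an odd prime power is cyclic, so $y/d'$ lies in one of at most $k^J$ classes modulo $d^k$. From \eqref{potential} we have
\[
(m+u+v)+v-ku=\rho+\frac{k+1}{2}(v-u).
\]
It follows from \eqref{heights}, \eqref{admissible} and \eqref{sizes} that a fibre of $r$ has at most
\[
k^J\left(1+2R^2\,2^{\rho+(k+1)(v-u)/2}\right)\leq3k^J\,2^{\rho}R^{(k+5)/2}\leq2^{\rho}R^{2k}
\]
elements. The same bound holds for $c$ by symmetry.

By Schur's test, the operator norm of $A(\alpha)$ is therefore at most $2^\rho R^{2k}$. Its rank is at most the number of rows, and since $t\geq2$ we have
\begin{equation}\label{rows}
(\text{number of rows})^{1/t}\leq2^{\phi-\rho}R^{k}.
\end{equation}
Together these give \eqref{trivial}.
\end{proof}

The bound \eqref{trivial} will be sufficient when $\rho$ is small. The next step is a procedure for reducing $\rho$.

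\subsection{Removing a prime}\label{step}
In this subsection we fix a configuration $(m,I,I')$ of level $j\leq J$ satisfying
\begin{equation}\label{nonterminal}
u\leq v\qquad\text{and}\qquad\rho>2ka_j.
\end{equation}
We also fix an integer $i\in[a_j,a_{j+1})$, and write $R=R_j$ and $M=2^i$. Then $\#\cP_i\leq M$ and $M\geq R$. The two triples
\[
(m-i,I,I')\qquad\text{and}\qquad(m-i,I\cup\{i\},I')
\]
are configurations of level $j+1$. Indeed, their values of $\rho$ are $\rho-i$ and $\rho-(k-1)i/2$, which are positive because $i<2a_j$. Moreover $|u+i-v|\leq\max\{i,v-u\}\leq a_{j+1}$. Let $B$ and $G$ be their respective matrices. The corresponding values of $\phi$ are
\begin{equation}\label{newpotentials}
\phi_B=\phi-i,\qquad\phi_G=\phi+i-\frac{(k+1)(t-1)}{2t}\,i.
\end{equation}

Let $\cY$ be the set of rationals attached to $B$, so that the set attached to $G$ is $\cQ_i\cY$. For $p\in\cP_i$, let $B_p$ be the part of $A$ coming from $x\in p\cY$, and put
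\[
A_i=\sum_{p\in\cP_i}B_p.
\]
By \eqref{peel}, the matrix $A$ is the sum of the $A_i$ over $i\in[a_j,a_{j+1})$.

The matrices $A$ and $B$ have the same row and column indices. No $p\in\cP_i$ divides the denominator of any of these indices, so multiplication by $p^k$ permutes the rows and permutes the columns. Let $U_p$ and $V_p$ be the corresponding permutation matrices. Multiplying \eqref{partialfractions} by $p^k$ shows that $r(px)=p^kr(x)$ and $c(px)=p^kc(x)$ for $x\in\cY$. Hence
\begin{equation}\label{dilate}
B_p(\alpha)=U_pB(p^k\alpha)V_p^*.
\end{equation}
We will bound $\|A_i\|_{2t}^2=\|A_iA_i^*\|_t$ by means of the identity
\begin{equation}\label{split}
A_iA_i^*=\sum_{p\in\cP_i}B_pB_p^*+\sum_{p\in\cP_i}(A_i-B_p)B_p^*.
\end{equation}
The first sum is close to its average. As in the Tur\'an--Kubilius inequality, the reason is that a non-zero integer has few prime factors.

\begin{lemma}\label{squarefunction}
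With the notation above,
\[
\Big\|\sum_{p\in\cP_i}B_pB_p^*\Big\|_t\ll2^{\phi}R^{3k}+n^{1/2}M^{1-1/t}\|B\|_{2t}^2.
\]
\end{lemma}

\begin{proof}
Let $\mathscr{H}$ be the space of bounded measurable functions $\Psi$ on $\R$, whose values are square matrices indexed by the rows of $A$, and which satisfy
\[
\Psi_{r,r'}(\alpha+1)=e(r-r')\Psi_{r,r'}(\alpha).
\]
Such a function is periodic, and the frequencies of its $(r,r')$ entry lie in $r-r'+\Z$. In particular $\Av\Psi$ is diagonal, and so belongs to $\mathscr{H}$. The matrices $\Psi(\alpha+1)$ and $\Psi(\alpha)$ are unitarily conjugate. Restriction to $[0,1)$ therefore identifies $(\mathscr{H},\|\cdot\|_q)$ isometrically with the bounded functions in $L^q([0,1];S_q)$. For $p\in\cP_i$, the map
\[
T_p\Psi(\alpha)=U_p\Psi(p^k\alpha)U_p^*
\]
sends $\mathscr{H}$ to itself and preserves each of these norms.

By \eqref{partialfractions} we have $BB^*\in\mathscr{H}$, and by \eqref{dilate} we have $B_pB_p^*=T_p(BB^*)$. By \eqref{heights}, the frequencies of $BB^*$ lie in $[-N,N]$ for some $N=2^{O(n)}$. Let $K$ be a de la Vall\'ee Poussin kernel on $\R$. Thus $\int|K|\leq3$ and $0\leq\widehat K\leq1$, with $\widehat{K}=1$ on $[-N,N]$ and $\widehat K=0$ outside $[-2N,2N]$. Define a linear map on $\mathscr{H}$ by
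\[
T\Psi=\sum_{p\in\cP_i}T_p\Psi_0,\qquad\text{where}\qquad\Psi_0=K*\Psi-\Av\Psi.
\]
The triangle inequality gives $\|T\Psi\|_\infty\leq4M\|\Psi\|_\infty$.

We next bound $T$ in the norm $\|\cdot\|_2$. Suppose that $\zeta$ is a frequency of some entry of $T_p\Psi_0$. Then $\zeta=p^k\zeta'$, where $\zeta'$ is a rational number with $0<|\zeta'|\leq2N$, whose denominator is $2^{O(n)}$ and is coprime to $p$. So the numerator of $\zeta$ is a non-zero multiple of $p$ of size $2^{O(n)}$. A given $\zeta$ therefore occurs for only $O(n)$ primes $p$. By Parseval's identity and the Cauchy--Schwarz inequality,
\[
\|T\Psi\|_2^2\ll n\sum_{p\in\cP_i}\|T_p\Psi_0\|_2^2\leq nM\|\Psi\|_2^2.
\]
Since $t\geq2$, the Riesz--Thorin theorem now yields
\[
\|T\Psi\|_t\ll(nM)^{1/t}M^{1-2/t}\|\Psi\|_t\leq n^{1/2}M^{1-1/t}\|\Psi\|_t.
\]

We apply this with $\Psi=BB^*$, for which $K*\Psi=\Psi$ and $\|\Psi\|_t=\|B\|_{2t}^2$. We have
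\[
\sum_{p\in\cP_i}B_pB_p^*=T(BB^*)+\sum_{p\in\cP_i}\Av(B_pB_p^*).
\]
Distinct positive rationals have distinct $k$-th powers. Hence the last sum is a diagonal matrix whose entry in row $r$ counts the $x\in\cP_i\cY\subseteq\cX$ with $r(x)=r$. By Lemma \ref{counting} and \eqref{rows}, its $S_t$-norm is at most $2^{\phi}R^{3k}$.
\end{proof}

The new congruence arises in the second sum of \eqref{split}.

\begin{lemma}\label{cross}
With the notation above,
\[
\sum_{p\in\cP_i}\|(A_i-B_p)B_p^*\|_t\leq M^{1-\theta/2}\left(\|A_i\|_{2t}+\|B\|_{2t}\right)^{1-\theta}\|G\|_{2t}^{\theta}\|B\|_{2t}.
\]
\end{lemma}

\begin{proof}
Write $H_p=A_i-B_p$ and $Z=|B|^{2t-2}$, and put
\[
W_p=\Av\tr\left(H_p^*H_p|B_p|^{2t-2}\right).
\]
We claim that
\begin{equation}\label{merge}
\sum_{p\in\cP_i}W_p=\Av\tr\left(G^*GZ\right).
\end{equation}

The sum $H_p$ runs over those $x\in p'\cY$ with $p'\in\cP_i\setminus\{p\}$. The map $x\mapsto\xi=x/p$ is a bijection from this set onto the set $\Xi_p$ of elements of $\cQ_i\cY$ whose denominator is divisible by $p$. The sets $\Xi_p$ partition $\cQ_i\cY$. For $\xi\in\Xi_p$, with denominator $pdd'$, we may write
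\[
\xi^k\equiv \pi(\xi)+r_0(\xi)+c(\xi)\pmod1,
\]
where the three terms have exact denominators $p^k$, $d^k$ and $d'^k$. In the matrix $G$, the element $\xi$ lies in row $\pi(\xi)+r_0(\xi)$ and column $c(\xi)$. Multiplying by $p^k$, we see that $r(x)=p^kr_0(\xi)$ and $c(x)=p^kc(\xi)$. Therefore
\[
U_p^*H_p(\beta/p^k)V_p=\sum_{\xi\in\Xi_p}e(\beta\xi^k)E_{r_0(\xi),c(\xi)}.
\]
By \eqref{dilate} we also have $|B_p(\beta/p^k)|^{2t-2}=V_pZ(\beta)V_p^*$. Substituting $\alpha=\beta/p^k$ in the definition of $W_p$, we obtain
\[
W_p=\sum_{\substack{\xi,\xi'\in\Xi_p\\ r_0(\xi)=r_0(\xi')}}\Av\left(e\big(\beta(\xi'^k-\xi^k)\big)Z_{c(\xi'),c(\xi)}(\beta)\right).
\]
The function $B$ has an integer period which is coprime to $p$, and hence so does $Z$. The average on the right therefore vanishes if $p$ divides the denominator of $\xi'^k-\xi^k$. We may thus impose the additional condition $\pi(\xi)=\pi(\xi')$.

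Two elements $\xi,\xi'$ of $\cQ_i\cY$ lie in the same row of $G$ precisely when they belong to the same $\Xi_p$ and have the same values of $\pi$ and $r_0$. Summing over $p$ therefore gives the expansion of $\Av\tr(G^*GZ)$, and this proves \eqref{merge}.

By \eqref{dilate} we have $\|H_p\|_{2t}\leq\|A_i\|_{2t}+\|B\|_{2t}$. Lemma \ref{threelines}, followed by H\"older's inequality in $p$, gives
\[
\sum_{p\in\cP_i}\|H_pB_p^*\|_t\leq\left(\|A_i\|_{2t}+\|B\|_{2t}\right)^{1-\theta}M^{1-\theta/2}\Big(\sum_{p\in\cP_i}W_p\Big)^{\theta/2}.
\]
By H\"older's inequality again, the right-hand side of \eqref{merge} is at most $\|G\|_{2t}^2\|B\|_{2t}^{2t-2}$. The lemma follows, since $\theta(t-1)=1$.
\end{proof}

\subsection{The induction}
Combining the last three lemmas gives a bound for every configuration.

\begin{proposition}\label{induction}
Let $n$ be sufficiently large in terms of $k$ and $t$, and let $1\leq j\leq J+1$. The matrix $A$ of any configuration of level $j$ satisfies
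\[
\|A\|_{2t}^2\leq2^{\phi}R_j^{7k}.
\]
\end{proposition}

\begin{proof}
We use downward induction on $j$. Write $R=R_j$ and $\Theta=2^\phi R^{7k}$. If $\rho\leq2ka_j$, then the claim follows from \eqref{trivial}. This covers the case $j=J+1$, since then either $A=0$ or $\rho\leq m\leq5a_{J+1}$.

We may therefore suppose that $j\leq J$ and, after transposing if necessary, that \eqref{nonterminal} holds. Fix $i\in[a_j,a_{j+1})$ and adopt the notation of \S\ref{step}. By \eqref{growth} and \eqref{parameters},
\[
R_{j+1}^{7k}\leq R^{7k+14k\eta}=R^{7k+\nu/2}.
\]
The inductive hypothesis and \eqref{newpotentials} now give
\[
\|B\|_{2t}^2\leq\Theta R^{\nu/2}M^{-1},\qquad\|G\|_{2t}^2\leq\Theta R^{\nu/2}M^{1-(k+1)(t-1)/(2t)}.
\]
Using $M\geq R$ and the definition of $\nu$, we deduce that
\[
\|B\|_{2t}^2\leq M^{1-1/t}\|B\|_{2t}^2\leq\Theta R^{-\nu/2}.
\]
Similarly, since $\theta\leq1$,
\begin{equation}\label{gain}
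M^{1-\theta/2}\|G\|_{2t}^{\theta}\|B\|_{2t}\leq\left(\Theta R^{\nu/2}\right)^{(1+\theta)/2}M^{\frac12-\frac{k+1}{4t}}\leq\Theta^{(1+\theta)/2}R^{-\nu/2}.
\end{equation}

Put $z=\Theta^{-1/2}(\|A_i\|_{2t}+\|B\|_{2t})$. Inserting these estimates into Lemmas \ref{squarefunction} and \ref{cross}, we find from \eqref{split} that
\[
z^2\ll R^{-4k}+n^{1/2}R^{-\nu/2}+z^{1-\theta}R^{-\nu/2}.
\]
Hence either $z^2\ll n^{1/2}R^{-\nu/2}$ or $z^{1+\theta}\ll R^{-\nu/2}$. In both cases $z\ll n^{1/4}R^{-\nu/4}$, which is at most $n^{-7/4}$ by \eqref{sizes}. There are at most $n$ values of $i$, so
\[
\|A\|_{2t}\leq\sum_{a_j\leq i<a_{j+1}}\|A_i\|_{2t}\ll n^{-3/4}\Theta^{1/2}.
\]
The implied constant does not depend on $j$ or on the configuration. For large $n$ we therefore have $\|A\|_{2t}\leq\Theta^{1/2}$, which closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given a large $P$, let $n$ be the largest integer for which $2^nR_1\leq P$, where $R_1=R_1(n)$. By \eqref{sizes} we have $n\ll\log P$ and $2^n\geq P(\log P)^{-O(1)}$. Take $\cA=\cA_1(n)$. By Lemma \ref{density}, this is a subset of $[1,P]$ of the required size.

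The triple $(n,\emptyset,\emptyset)$ is a configuration of level $1$ with $\phi=n$, and its matrix has the single entry $F_{\cA}$. Proposition \ref{induction} gives
\[
\int_0^1|F_{\cA}(\alpha)|^{2t}\dd\alpha\leq\left(2^nR_1^{7k}\right)^{t}\leq P^t(\log P)^{O(1)}.\qedhere
\]
\end{proof}

\begin{remark}
The hypothesis $2t<k+1$ is needed to make the exponent of $M$ in \eqref{gain} negative. A single congruence modulo $p^k$ multiplies the number of rows by about $M^k$. By \eqref{dilate}, all the $B_p$ are dilates of the same matrix. This is what allows \eqref{merge} to collect every fraction with denominator $p^k$, for all $p\in\cP_i$, into one matrix with about $M^{k+1}$ times as many rows.
\end{remark}

\section{Technical Lemmas}\label{technical}

We need two classical estimates for the applications, and include the short proofs.

\subsection{A divisor sum}
We use van der Corput's inequality \cite{vdC,Landreau}. It states that for each integer $r\geq1$ there is a constant $C_r$ such that, for all $h\geq1$,
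\begin{equation}\label{vdC}
\tau(h)\leq C_r\sum_{\substack{d\mid h\\ d\leq h^{1/r}}}\tau(d)^{C_r},
\end{equation}
where $\tau$ is the divisor function.

\begin{lemma}\label{divisor}
Fix integers $k\geq2$ and $b\geq1$. Uniformly for $P\geq2$ and integers $|h|\leq P^b$, we have
\[
\sum_{\substack{y\leq P\\ y^k\neq h}}\tau(|y^k-h|)\ll P(\log P)^{O(1)},
\]
where the implied constants depend only on $k$ and $b$.
\end{lemma}

\begin{proof}
Let $\varrho(d)$ count the solutions of $y^k\equiv h\pmod d$. We first show that
\begin{equation}\label{local}
\varrho(p^l)p^{-l}\leq2kp^{-\lceil l/k\rceil}
\end{equation}
for every prime power $p^l$. If $p^l\mid h$, then the solutions are the multiples of $p^{\lceil l/k\rceil}$. Otherwise solutions exist only if $p^{kw}\,\|\,h$ for some $w$ with $kw<l$. They then have the form $p^wy'$, where the unit $y'$ lies in one of at most $2k$ classes modulo $p^{l-kw}$. Their density is at most $2kp^{-(l-(k-1)w)}$, and the integer $l-(k-1)w$ exceeds $l/k$. This proves \eqref{local}.

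Since $|y^k-h|\leq P^{k+b}$, we may apply \eqref{vdC} with $r=k+b$. The sum in the lemma is then
\[
\ll P\sum_{d\leq P}\frac{\tau(d)^{C_r}\varrho(d)}{d}\leq P\prod_{p\leq P}\left(1+O\left(\frac1p\right)\right)\ll P(\log P)^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Small degrees}

\begin{lemma}\label{small}
The conclusion of Theorem \ref{main} also holds for $k=2$ and $k=3$.
\end{lemma}

\begin{proof}
Let $\cA$ consist of all the integers in $[1,P]$. Since $2t<4$, it suffices by H\"older's inequality to show that the equation $y_1^k-y_2^k=y_3^k-y_4^k$ has $\ll P^2(\log P)^{O(1)}$ solutions in $\cA$. There are at most $P^2$ solutions with $y_3=y_4$. For fixed $y_3\neq y_4$, the difference $y_1-y_2$ divides $y_3^k-y_4^k$, and its value determines $y_1$ and $y_2$ by convexity. The required bound now follows from Lemma \ref{divisor}.
\end{proof}

\section{Applications of the mean value estimate}\label{applications}

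In this section, implied constants may depend on $\mathbf{k}$ and $\epsilon$. Put
\[
\gamma=\sum_{i=1}^s\frac1{k_i},\qquad P_i=\left(\frac{X}{s+1}\right)^{1/k_i},\qquad\Pi=P_1\cdots P_s\asymp X^{\gamma},\qquad L=\log X.
\]
Suppose that we have chosen real numbers $\sigma_i\in[2,k_i+1)$. By Theorem \ref{main} and Lemma \ref{small}, there are sets of integers $\mathcal{B}_i\subseteq[1,P_i]$ whose Weyl sums $F_i(\alpha)=\sum_{y\in\mathcal{B}_i}e(\alpha y^{k_i})$ satisfy
\begin{equation}\label{input}
\#\mathcal{B}_i\geq P_iL^{-O(1)},\qquad\|F_i\|_{\sigma_i}^2\leq P_iL^{O(1)}.
\end{equation}
The integral
\[
S=\int_0^1|F_1(\alpha)\cdots F_s(\alpha)|^2\dd\alpha
\]
counts the solutions of $\sum_iy_i^{k_i}=\sum_iz_i^{k_i}$ with $y_i,z_i\in\mathcal{B}_i$.

\subsection{Proof of Corollaries \ref{unlike} and \ref{like}}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
N_{\mathbf{k}}(X)\geq\frac{(\#\mathcal{B}_1\cdots\#\mathcal{B}_s)^2}{S}\geq\frac{\Pi^2L^{-O(1)}}{S}.
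\end{equation}
If \eqref{unlikecondition} holds, we can choose $\sigma_i<k_i+1$ with $\sum_i2/\sigma_i\leq1$. H\"older's inequality and \eqref{input} then give $S\leq\Pi L^{O(1)}$, and the first assertion of Corollary \ref{unlike} follows from \eqref{CS}.

Now suppose that $\sum_i2/(k_i+1)=1$. Let $0<\epsilon<1$ and take $\sigma_i=k_i+1-\epsilon$. Since $|F_i|\leq P_i$, we have
\[
\int_0^1|F_i(\alpha)|^{k_i+1}\dd\alpha\leq P_i^{(k_i+1+\epsilon)/2}L^{O(1)}.
\]
H\"older's inequality gives
\[
S\leq\prod_{i=1}^s\|F_i\|_{k_i+1}^2\leq\Pi L^{O(1)}\prod_{i=1}^sP_i^{\epsilon/(k_i+1)}\leq\Pi X^{\epsilon/2}L^{O(1)},
\]
and the second assertion follows from \eqref{CS}.

When all the exponents equal $k$, the left-hand side of \eqref{unlikecondition} is $s/(k+1)$. This is less than $1/2$ for $k\geq2s$, and equals $1/2$ for $k=2s-1$. This proves Corollary \ref{like}. \qed

\subsection{Proof of Corollary \ref{square}}
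Take $\sigma_i=k_i$ and put $\lambda=1/(2\gamma)$. Then $0<\lambda\leq1$ and $\sum_i2\lambda/k_i=1$. Using $|F_i|\leq P_i$, H\"older's inequality and \eqref{input}, we obtain
\[
S\leq\Pi^{2-2\lambda}\prod_{i=1}^s\|F_i\|_{k_i}^{2\lambda}\leq\Pi^{2-\lambda}L^{O(1)}\ll\Pi^2X^{-1/2}L^{O(1)}.
\]
Let $P_0=(X/(s+1))^{1/2}$, and let $S'$ count the solutions of
\[
x_1^2-x_2^2=\sum_{i=1}^s\left(y_i^{k_i}-z_i^{k_i}\right)
\]
with $1\leq x_1,x_2\leq P_0$ and $y_i,z_i\in\mathcal{B}_i$. The solutions with $x_1=x_2$ number at most $P_0S\ll\Pi^2L^{O(1)}$.

In every other solution the right-hand side is a non-zero integer $w$, and each such $w$ allows at most $\tau(|w|)$ pairs $(x_1,x_2)$. Fix all the $y_i$ and $z_i$ except $y_1$. Then $w=y_1^{k_1}-h$ with $|h|\leq X$, so Lemma \ref{divisor} applies to the sum over $y_1$. These solutions therefore also number $\ll\Pi^2L^{O(1)}$.

Thus $S'\ll\Pi^2L^{O(1)}$. By the Cauchy--Schwarz inequality, the number of integers up to $X$ of the form \eqref{squareplus} is at least
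\[
\frac{\left(\lfloor P_0\rfloor\,\#\mathcal{B}_1\cdots\#\mathcal{B}_s\right)^2}{S'}\geq XL^{-O(1)},
\]
as required. \qed

\end{document}
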